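\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\tL}{\mathtt{L}}
\newcommand{\tR}{\mathtt{R}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\title{A non-Hopfian group of intermediate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated torsion group of intermediate growth
which is isomorphic to its quotient by a subgroup of order two.
Thus subexponential growth does not imply the Hopf property.
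\end{abstract}

\maketitle

\section{Introduction}

A group is {\em Hopfian} if it is not isomorphic to any of its proper quotients.
The {\em growth function} $\gamma(n)$ of a finitely generated group counts its elements
of word length at most $n$. The growth is {\em subexponential} if $\gamma(n)^{1/n}\to 1$,
and {\em intermediate} if in addition $\gamma$ is not bounded by a polynomial.
By Gromov's theorem~\cite{Gromov}, groups of polynomial growth are virtually nilpotent.
They are therefore residually finite, and Hopfian by Mal'cev's theorem~\cite{Malcev}.
Much work has gone into deciding which algebraic properties of these groups
survive under subexponential growth (see \cite{Grigorchuk2, Mann} for surveys).
To our knowledge, the following case has remained open.

\begin{itemize}
\item Is every finitely generated group of subexponential growth Hopfian?
\end{itemize}

The first groups of intermediate growth, due to Grigorchuk~\cite{Grigorchuk},
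are residually finite and so Hopfian.
Erschler~\cite{Erschler} found examples which are not residually finite.
Nekrashevych~\cite{Nek2} found simple ones, and these are again Hopfian.
Bartholdi and Erschler~\cite{BE2} embedded every countable group of locally subexponential growth
in a finitely generated group of subexponential growth.
This gives infinitely generated non-Hopfian subgroups, but their endomorphisms need not extend.
In the other direction, the classical non-Hopfian groups of
Hall~\cite{Hall}, Baumslag and Solitar~\cite{BS} and Abels~\cite{Abels} grow exponentially.
By a theorem of Chou~\cite{Chou}, so does every finitely generated non-Hopfian
elementary amenable group.

Kim and Lee~\cite{KL} obtained a non-Hopfian group
that is hyperbolic relative to a Hopfian subgroup (see also \cite{KAL}, and \cite{SW} for a related device).
They begin with an endomorphism that is neither injective nor surjective.
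Then they enlarge the group so that the missing generators can be recovered
from the image by conjugation.
Their conjugators are stable letters, which create free subgroups.
We also recover generators by conjugation, but use conjugators of finite order acting on a rooted tree.

We need some notation. All actions are on the right, and $i'=3-i$ for $i\in\{1,2\}$.
Fix $m\ge 2$. The generators $a,b,c$ of the first Grigorchuk group act on
$Y=\{\tL,\tR\}^m$, and the commuting involutions $b,c$ fix the points
$p=\tR^m$ and $q=\tR^{m-1}\tL$ (see Section~\ref{subsec:grig}).
Let $Y_1,Y_2$ be copies of $Y$, let $p_i,q_i\in Y_i$ be the copies of $p,q$, and put
\[
X=\{0,1,2\}\sqcup Y_1\sqcup Y_2 .
\]
Let $A_0$ be the elementary abelian $2$-group with basis $a_0,u_0$.
For $i=1,2$, let $A_i$ be the one with basis $b_i,c_i,s_i,t_i,u_i$. Put $\bF=A_0\ast A_1\ast A_2$.
Define $\pi:\bF\to\Sym(X)$ by the following rules, in which points that are not mentioned are fixed:
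\begin{itemize}
\item $\pi(a_0)$ acts as $a$ on both $Y_1$ and $Y_2$;
\item $\pi(b_i)$ and $\pi(c_i)$ act as $b$ and $c$ on $Y_i$;
\item $\pi(s_i)=(0\ \, p_i)$, $\pi(t_i)=(i'\ \, q_i)$ and $\pi(u_0)=\pi(u_1)=\pi(u_2)=1$.
\end{itemize}
Let $D$ be the dihedral group of order $8$, generated by involutions $\delta_0,\delta_1$,
and let $\zeta=[\delta_0,\delta_1]$ be its central involution.
Define $\lambda:\bF\to D$ by sending $u_0$ to $\delta_0$, both $u_1$ and $u_2$ to $\delta_1$,
and the other basis elements to $1$.

Put $W=\{0,1,2\}^{\mathbb N}\subset X^{\mathbb N}$ and $\Lambda=X^{\mathbb N}\times D$.
To $w\in W$ we attach three sequences
\[
\xi_0(w)=w,\qquad \xi_1(w)=1^\infty,\qquad \xi_2(w)=2^\infty .
\]
Since $\pi(A_i)$ fixes every letter of $\xi_i(w)$, the following rule defines an action
$\rho_w$ of $\bF$ on $\Lambda$. Let $h\in A_i$ and $(\mathbf x,\delta)\in\Lambda$.
If $\mathbf x=\xi_i(w)$, then $\rho_w(h)$ replaces $\delta$ by $\delta\lambda(h)$.
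Otherwise $\rho_w(h)$ applies $\pi(h)$ to the first letter at which $\mathbf x$ differs from $\xi_i(w)$.
Nothing else is changed.
Let $\bF$ act on $\Omega=W\times\Lambda$ by acting through $\rho_w$ on each $\{w\}\times\Lambda$.

For $i=1,2$, let $\mu_i$ be the involution of $W$ which fixes $i^\infty$ and which, in any other sequence,
applies the transposition $(0\ \, i')$ to the first letter different from $i$.
It acts on $\Omega$ through the first coordinate.
Put $\tau=\mu_1\mu_2$ and $w_n=1^\infty\tau^n$.
Finally, for a finite set $P\subset W\times X^{\mathbb N}$, let $\zeta_P$ be the permutation of $\Omega$
which multiplies the $D$-coordinate by $\zeta$ on $P\times D$ and fixes all other points.

\begin{theorem}
\label{thm:main}
Let $m$ be sufficiently large, and let $\bH$ be the image of $\bF$ in $\Sym(\Omega)$.
Let $\bN$ consist of those $\zeta_P\in\bH$ for which $P$ meets $\{w_n\}\times X^{\mathbb N}$
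in an even number of points for every $n\ge 0$.
Then $\bN$ is a normal subgroup of $\bH$, and $\bG=\bH/\bN$ is a finitely generated
non-Hopfian torsion group of intermediate growth. Specifically:
\begin{enumerate}[\rm (i)]
\item $\mu_1$ and $\mu_2$ normalize $\bH$.
\item $\bG$ has a surjective endomorphism whose kernel has order two.
\item There are $\kappa>0$ and $\beta<1$ such that the growth functions of $\bH$ and $\bG$
are at most $\exp(\kappa n^\beta)$.
\item $\bH$ and $\bG$ are torsion groups.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[\rm (1)]
\item
The most direct use of a conjugator fixed by the endomorphism cannot work.
Suppose that $\varphi$ fixes $t$ and $v$, that $\varphi(u)=t^{-1}ut$, and that $1\ne[u,v]\in\ker\varphi$.
Put $x_n=t^{-n}ut^n$. Then $v$ commutes with $x_1,x_2,\dots$ but not with $x_0$.
Hence $x_n\notin\langle x_{n+1},x_{n+2},\dots\rangle$ for $n=0$, and by conjugation for all $n$.
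So the $2^n$ products $x_0^{e_0}\cdots x_{n-1}^{e_{n-1}}$ with $e_k\in\{0,1\}$ are distinct.
They have length $O(n)$, so the growth is exponential.
Our conjugators are instead words that involve the generators being conjugated.

\item
Several ingredients are borrowed.
Contraction arguments for growth and torsion go back to Grigorchuk~\cite{Grigorchuk},
and their weighted form to Bartholdi~\cite{Bartholdi}.
The coordinate $D$ is a permutational extension, as in Bartholdi and Erschler~\cite{BE1}.
The counting of traverses comes from Nekrashevych~\cite{Nek2} and
Bartholdi, Nekrashevych and Zheng~\cite{BNZ}.
A Cantor set of tree actions permuted by partial conjugations appears in \cite{Nek1}.
The passage from $\bH$ to $\bG$ follows Hall's idea~\cite{Hall} of factoring out
a part of the centre which an automorphism enlarges.
What we add is a family of actions in which the parameter $w$ can be moved along an infinite orbit,
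while the group acting on all members of the family at once still grows subexponentially.
\end{enumerate}
\end{remark}

Section~\ref{sec:prelim} contains two standard estimates and the recursive description of $\rho_w$.
The four parts of Theorem~\ref{thm:main} are proved in Sections~\ref{sec:i}--\ref{sec:iv}.
In Section~\ref{sec:i} we realize $\mu_i$ by fixing $A_1,A_2$ and conjugating $A_0$.
In Section~\ref{sec:ii} we deduce that $\tau$ conjugates $\bN$ to a subgroup containing $\bN$ with index two.
Section~\ref{sec:iii} bounds the growth. The point there is that $Y_1$ and $Y_2$
are crossed very rarely when $m$ is large, whereas $W$ has only three letters whatever $m$ is.
The same estimates give torsion in Section~\ref{sec:iv}.

\section{Preliminaries}
\label{sec:prelim}

Throughout, $C$ denotes a constant which depends only on $m$ and may change from one occurrence to the next.

\subsection{Traverses for the Grigorchuk group}
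\label{subsec:grig}

The first Grigorchuk group acts on finite words over $\{\tL,\tR\}$.
The generator $a$ changes the first letter, and
\[
\begin{aligned}
(\tL y)b&=\tL(ya), &\quad (\tL y)c&=\tL(ya), &\quad (\tL y)d&=\tL y,\\
(\tR y)b&=\tR(yc), & (\tR y)c&=\tR(yd), & (\tR y)d&=\tR(yb).
\end{aligned}
\]
The set $B=\{1,b,c,d\}$ is a Klein four-group, and $\langle a,b,c\rangle$ is transitive on $Y$
for every $m$ (see \cite[Chapter~VIII]{Harpe}). The formulas show that $B$ fixes $p$ and $q$.

Let $\omega=\omega_1\cdots\omega_r$ be a word over $\{a\}\cup B$, in which the letter $1$ is allowed.
Its {\em trajectories} are the sequences $(y,y\omega_1,\dots,y\omega_1\cdots\omega_r)$ with $y\in Y$.
A {\em traverse} is a segment of a trajectory which leads from $p$ to $q$, or from $q$ to $p$,
and has no other term in $\{p,q\}$.
Let $T_m(\omega)$ be the total number of traverses in all trajectories, and put
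\[
\eta=6\,(5/6)^{m-1}.
\]
The next lemma is a variant of estimates in \cite{Bartholdi, BE1, BNZ}.

\begin{lemma}
\label{lem:traverse}
If $\omega$ has at most $n$ letters $a$, then $T_m(\omega)\le\eta n+C$.
\end{lemma}

\begin{proof}
Give the letters $1,a,b,c,d$ the weights $0,3,3,2,1$, and let $\|\omega\|$ be the total weight of $\omega$.
Replacing two adjacent letters from $B$ by their product does not increase the weight.
Nor does it change $T_m$, because $B$ fixes $p$ and $q$.
After all such replacements we have $\|\omega\|\le 6n+3$.
So it is enough to find constants $C_m$, $m\ge1$, such that for all words $\omega$,
\[
T_m(\omega)\le(5/6)^{m-1}\|\omega\|+C_m .
\]

For $m=1$, each letter $a$ accounts for two traverses and there are no others, so $C_1=0$ will do.
Let $m\ge2$. As above, we may assume that no two letters from $B$ are adjacent in $\omega$.
For $e\in\{\tL,\tR\}$, let $\omega^e$ be the word of length $r$ which lists the transformations
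that the letters of $\omega$ successively apply to the tail $y$ of a word $ey$.
A letter $1$ or $a$ of $\omega$ contributes $1$ to both $\omega^{\tL}$ and $\omega^{\tR}$.
A letter $b$, $c$ or $d$ contributes the pair $\{a,c\}$, $\{a,d\}$ or $\{1,b\}$, of weight $5$, $4$ or $3$.
Unless it is the first letter of $\omega$, it is preceded by $a$, and these two letters together weigh $6$, $5$ or $4$.
Hence
\[
\|\omega^{\tL}\|+\|\omega^{\tR}\|\le\tfrac56\|\omega\|+5 .
\]
Erasing the first letter of each point maps the trajectories of $\omega$ bijectively to those of
$\omega^{\tL}$ and $\omega^{\tR}$ on level $m-1$, and sends $p,q$ to the points $p,q$ of that level.
The image of a traverse contains a traverse, and different traverses of one trajectory have no step in common.
So $T_m(\omega)\le T_{m-1}(\omega^{\tL})+T_{m-1}(\omega^{\tR})$, and we can take $C_m=2C_{m-1}+5$.
\end{proof}

\subsection{Diameters of finite quotients}

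Let $F$ be a group with a symmetric generating set. Diameters of quotients of $F$ refer to the image of this set.

\begin{lemma}
\label{lem:schreier}
Let $R'\le R$ be normal subgroups of $F$, and let $k,r\ge1$.
Suppose that $F/R$ has diameter at most $k$, and that $R/R'$ either has order at most $r$
or is an elementary abelian $2$-group of rank at most $r$.
Then $F/R'$ has diameter at most $4kr$.
\end{lemma}

\begin{proof}
By Schreier's lemma, $R$ is generated by elements of length at most $2k+1\le3k$.
In both cases every element of $R/R'$ is a product of at most $r$ of them.
So the diameter is at most $3kr+k$.
\end{proof}

\subsection{Tokens and sections}

Fix $j\in\{0,1,2\}$, and write $f\in\bF$ as a word over $A_0\cup A_1\cup A_2$.
Place a token on each point of $X$, and let the letters of the word move the tokens by $\pi$, one letter at a time.
Each letter is {\em collected} by exactly one token.
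A letter from $A_0$ is collected by the token then standing at $j$,
and a letter from $A_i$, $i=1,2$, by the token then standing at $i$.
The {\em section} $f_{j,x}\in\bF$ is the product, in order, of the letters collected by the token that started at $x$.

A letter does not move the token that collects it, so $f_{j,x}$ does not depend on the chosen word.
The definition gives
\begin{equation}
\label{equ:cocycle}
(ff')_{j,x}=f_{j,x}\,f'_{j,\,x\pi(f)} .
\end{equation}
Identify $\Lambda$ with $X\times\Lambda$ by splitting off the first letter. Then for all $w\in W$,
\begin{equation}
\label{equ:recursion}
(x,\mathbf y)\,\rho_{jw}(f)=\bigl(x\pi(f),\ \mathbf y\,\rho_w(f_{j,x})\bigr).
\end{equation}
For a single letter this is the definition of $\rho_{jw}$, and the general case follows from (\ref{equ:cocycle}).

For $i=1,2$, put $\bF_i=A_0\ast A_i$. The group $\pi(\bF_i)$ fixes $i$, so
\begin{equation}
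\label{equ:together}
f_{i,i}=f\quad\text{and}\quad f_{i,x}=1\qquad(f\in\bF_i,\ x\ne i).
\end{equation}
Also $\xi_0(i^\infty)=\xi_i(i^\infty)$, and therefore
\begin{equation}
\label{equ:limit}
\text{for $f\in\bF_i$, the permutation $\rho_{i^\infty}(f)$ depends only on $\pi(f)$ and $\lambda(f)$.}
\end{equation}

\section{Proof of Theorem~1.1({\rm i})}
\label{sec:i}

Fix $i\in\{1,2\}$. Choose a word $g$ in $a,b,c$ with $pg=q$.
Since $p$ and $q$ begin with the same letter, $a$ occurs in $g$ an even number of times.
Let $g_i$ be the same word written in $a_0,b_i,c_i$, and put
\[
z_i=t_i\,g_i^{-1}s_i\,g_i\,t_i\in\bF_i .
\]
Then $\pi(g_i^{-1}s_ig_i)=(0\ \, q_i)$, so $\pi(z_i)=(0\ \, i')$. Also $\lambda(z_i)=1$.

\medskip
\noindent{\bf Claim A.}
{\it For all $h\in A_0$ and $w\in W$, we have $\rho_w(z_i^{-1}hz_i)=\rho_{w\mu_i}(h)$.}

\begin{proof}
The letters of $g_i$ fix $0,1,2$. So a token starting at $x\ne i$ collects from $g_i$
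either nothing or all the letters $a_0$. In both cases $(g_i)_{j,x}=1$.
The elements $s_i$ and $t_i$ also fix $i$ and have trivial sections at all $x\neq i$.
By (\ref{equ:cocycle}),
\[
(z_i)_{j,x}=1\qquad\text{for all $j$ and all $x\ne i$.}
\]
Put $f=z_i^{-1}hz_i$, and write $x^*$ for the image of $x$ under $(0\ \, i')$.
Since $\pi(h)$ fixes $0$ and $i'$, we have $\pi(f)=\pi(h)$. Moreover $\lambda(f)=\lambda(h)$.
So the claim holds for $w=i^\infty$ by (\ref{equ:limit}).

Next let $w=jw'$ with $j\ne i$, so that $w\mu_i=j^*w'$. By (\ref{equ:cocycle}),
\[
f_{j,i}=\bigl((z_i)_{j,i}\bigr)^{-1}h_{j,i}\,(z_i)_{j,i}=1=h_{j^*,i},
\qquad
f_{j,x}=h_{j,x^*}=h_{j^*,x}\quad(x\ne i).
\]
Thus (\ref{equ:recursion}) gives $\rho_{jw'}(f)=\rho_{j^*w'}(h)$, as required.

Finally, $(iw)\mu_i=i(w\mu_i)$. So by (\ref{equ:recursion}) and (\ref{equ:together}),
the claim for $w$ implies the claim for $iw$.
Induction on the number of initial letters $i$ now covers all $w\neq i^\infty$.
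\end{proof}

Claim~A says that $\mu_ih\mu_i$ and $z_i^{-1}hz_i$ are the same permutation of $\Omega$ for $h\in A_0$.
The restrictions of $\rho_w$ to $A_1$ and $A_2$ do not depend on $w$, so $\mu_i$ commutes with these two groups.
Hence $\mu_i\bH\mu_i\subseteq\bH$. As $\mu_i^2=1$, equality holds, and Theorem~\ref{thm:main}(i) is proved.

In terms of generators, conjugation by $\mu_i$ is the substitution $\sigma_i$ which fixes $A_1,A_2$
and conjugates $A_0$ by $z_i$.
It is onto because, in $\bH$, the element $\sigma_i(z_i)$ of the image conjugates $\sigma_i(A_0)$ back to $A_0$.
This resembles the role that the stable letters play in \cite{KL}.

\section{Proof of Theorem~1.1({\rm ii})}
\label{sec:ii}

We first check that $\tau$ moves the parameter $1^\infty$ along an infinite orbit.

\medskip
\noindent{\bf Claim B.}
{\it The sequences $w_n$, $n\in\mathbb Z$, are pairwise distinct.}

\begin{proof}
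Every element of $\langle\mu_1,\mu_2\rangle$ has the form $\tau^n$ or $\mu_1\tau^n$, and $\mu_1$ fixes $1^\infty$.
So $O=\{w_n:n\in\mathbb Z\}$ is an orbit of $\langle\mu_1,\mu_2\rangle$.
Each $\mu_i$ changes at most one letter, so $2^\infty\notin O$.
Therefore the involution $\mu_1$ has exactly one fixed point in $O$, and the involution $\mu_2$ has none.
If $O$ were finite, its cardinality would be both odd and even.
So $O$ is an infinite orbit of $\tau$.
\end{proof}

For $k=0,1$, let $E_k$ be the set of all $\zeta_P$ such that $P$ meets $\{w_n\}\times X^{\mathbb N}$
in an even number of points for every $n\ge k$.
The product of $\zeta_P$ and $\zeta_Q$ corresponds to the symmetric difference of $P$ and $Q$.
So $E_0\le E_1$ are groups, and the index is at most two.

Each $f\in\bH$ induces a permutation of $W\times X^{\mathbb N}$ which preserves the first coordinate,
and acts on the $D$-coordinate by right multiplications.
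As $\zeta$ is central in $D$, we get $f^{-1}\zeta_Pf=\zeta_{Pf}$.
Thus $\bN=\bH\cap E_0$ and $\bN'=\bH\cap E_1$ are normal in $\bH$.
Likewise $\tau^{-1}\zeta_P\tau=\zeta_{P\tau}$, so $\tau^{-1}E_0\tau=E_1$.
By Section~\ref{sec:i}, conjugation by $\tau$ is an automorphism of $\bH$.
It maps $\bN$ onto $\bN'$, whence $\bH/\bN'\cong\bH/\bN=\bG$.

The elements $u_0$ and $u_1$ act trivially on $W\times X^{\mathbb N}$.
The first multiplies the $D$-coordinate by $\delta_0$ over the points $(w,w)$,
and the second multiplies it by $\delta_1$ over the points $(w,1^\infty)$.
Hence $[u_0,u_1]$ acts as $\zeta_P$ with $P=\{(w_0,1^\infty)\}$.
This element lies in $\bN'$ by Claim~B, and it does not lie in $\bN$.
So $\bN'/\bN$ has order two, and the composition
\[
\bG=\bH/\bN\longrightarrow\bH/\bN'\cong\bG
\]
is the endomorphism required in Theorem~\ref{thm:main}(ii).

\section{Proof of Theorem~1.1({\rm iii})}
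\label{sec:iii}

For $f\in\bF$, let $|f|$ be the length of its reduced form in the free product,
and let $n_i(f)$ be the number of letters from $A_i$ in that form.
Let $|f|_{\bH}$ be the word length of the image of $f$ in $\bH$ with respect to $A_0\cup A_1\cup A_2$.
These functions are subadditive, and
\begin{equation}
\label{equ:length}
|f|_{\bH}\le|f|\le2n_1(f)+2n_2(f)+1 .
\end{equation}

\begin{proposition}
\label{prop:one_step}
Let $f\in\bF$, $i\in\{1,2\}$ and $j\in\{0,1,2\}$. Then $\sum_{x\in X}n_i(f_{j,x})$ is at most
\begin{enumerate}[\rm (a)]
\item $n_i(f)$ in all cases;
\item $\eta\,n_{i'}(f)+C$ if $j\ne i$;
\item $\eta\,n_i(f)+C$ if $j=i'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let the reduced word of $f$ move the tokens.
Part (a) holds because each letter is collected only once.

A token can enter or leave $Y_i$ only under a letter from $A_i$,
by a step between $0$ and $p_i$ or between $i'$ and $q_i$.
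So tokens travel along the chain
\[
1\ \longleftrightarrow\ Y_2\ \longleftrightarrow\ 0\ \longleftrightarrow\ Y_1\ \longleftrightarrow\ 2 .
\]
A {\em crossing} of $Y_i$ is a stay of a token in $Y_i$ which begins by entering at one of $p_i,q_i$
and ends by leaving from the other.

We claim that there are at most $\eta\,n_i(f)+C$ crossings of $Y_i$, for $i=1,2$.
Let $h_1,\dots,h_n$ be the letters of $f$ from $A_i$, in order.
Let $e_k\in B$ correspond to the $\langle b_i,c_i\rangle$-component of $h_k$.
The subword between $h_k$ and $h_{k+1}$ acts on $Y_i$ as some $\alpha_k\in\{1,a\}$. Put
\[
\omega=e_1\alpha_1e_2\cdots\alpha_{n-1}e_n .
\]
A token which lies in $Y_i$ both before and after $h_k$ is moved by $e_k$.
So a crossing which begins at $h_k$ and ends at $h_l$ follows a trajectory of $\omega$
from just after $e_k$ to just before $e_l$, and this segment contains a traverse.
Two different crossings never occupy the same point at the same time, so they give different traverses.
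The claim follows from Lemma~\ref{lem:traverse}.

Now consider the word collected by the token that starts at $x$.
It has at least $n_i(f_{j,x})$ maximal blocks of letters from $A_i$.
Between two consecutive blocks, the token travels from $i$ to $j$ or $i'$, where it collects another letter.
If $j\ne i$, it crosses $Y_{i'}$ on the way. If $j=i'$, it crosses $Y_i$ as well.
Hence $\sum_xn_i(f_{j,x})$ exceeds the number of crossings of $Y_{i'}$ in case (b),
or of $Y_i$ in case (c), by at most $|X|$.
\end{proof}

Proposition~\ref{prop:one_step} does not reduce $n_i$ when $j=i$.
The next bound makes up for this. Put $K=2^{18}|X|^3$.

\begin{proposition}
\label{prop:diameter}
Let $i\in\{1,2\}$. Then $|f|_{\bH}<K$ for all $f\in\bF_i$.
Consequently $\bF_i$ has finite image in $\bH$, and
\begin{equation}
\label{equ:K}
|f|_{\bH}\le K\bigl(n_{i'}(f)+1\bigr)\qquad\text{for all }f\in\bF .
\end{equation}
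\end{proposition}

\begin{proof}
The set $X_i=Y_i\cup\{0,i'\}$ is invariant under $\pi(\bF_i)$.
Let $R_1$ be the kernel of the action of $\bF_i$ on it.
Each $y\in Y_i$ is the image of $p_i$ under a word of length less than $2^m$ in $a_0,b_i,c_i$.
Conjugating $s_i$ by this word gives the transposition $(0\ \, y)$,
and conjugating $(0\ \, q_i)$ by $t_i$ gives $(0\ \, i')$.
All these words have length less than $|X|=2^{m+1}+3$.
Every transposition of $X_i$ is a product of at most three transpositions that move $0$.
So $\bF_i/R_1=\Sym(X_i)$, and its diameter is at most $3|X|^2$.

Let $R_2$ consist of those $f\in R_1$ which have trivial image in $A_0\times A_i$ and satisfy $\lambda(f)=1$.
Then $|R_1/R_2|\le4\cdot32\cdot8=2^{10}$.
The action of $\bF_i$ on $Y_{i'}$ factors through $A_0$, so $\pi(R_2)=1$.

Let $f\in R_2$ and $j\ne i$. The token at $i$ never moves, and it collects exactly the letters from $A_i$.
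So $f_{j,i}=1$, and $f_{j,x}\in A_0$ for every $x$.
By (\ref{equ:cocycle}), the map
\[
R_2\to A_0^{\,2|X|},\qquad f\mapsto(f_{j,x})_{j\ne i,\ x\in X},
\]
is a homomorphism whose kernel $R_3$ is normal in $\bF_i$.
Thus $R_2/R_3$ is an elementary abelian $2$-group of rank at most $4|X|$.
Two applications of Lemma~\ref{lem:schreier} show that $\bF_i/R_3$ has diameter at most
\[
3|X|^2\cdot(4\cdot2^{10})\cdot(4\cdot4|X|)<K .
\]

It remains to see that every $f\in R_3$ is trivial in $\bH$.
By (\ref{equ:recursion}), $\rho_{jw}(f)=1$ for all $j\ne i$ and all $w$.
By (\ref{equ:recursion}) and (\ref{equ:together}), $\rho_w(f)=1$ implies $\rho_{iw}(f)=1$.
By (\ref{equ:limit}), $\rho_{i^\infty}(f)=1$. This covers all of $W$.

Inequality (\ref{equ:K}) follows, since any $f\in\bF$ is a product of $n_{i'}(f)$ letters from $A_{i'}$
and $n_{i'}(f)+1$ elements of $\bF_i$.
\end{proof}

We can now choose $m$. As $m\to\infty$, we have $K=O(8^m)$, while $8\cdot(5/6)^{12}<1$.
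So every sufficiently large $m$ satisfies
\begin{equation}
\label{equ:choice}
4\cdot3^{12}\,\eta+2K\eta^{12}\le\tfrac14 .
\end{equation}
We assume this from now on.

Put $V=\{0,1,2\}^{12}\times X^{12}$.
For $\mathbf v=(j_1\cdots j_{12},\,x_1\cdots x_{12})\in V$, write
\[
f_{\mathbf v}=(\cdots(f_{j_1,x_1})_{j_2,x_2}\cdots)_{j_{12},x_{12}} .
\]
Splitting off twelve letters of both sequences identifies $\Omega$ with $V\times\Omega$.
By (\ref{equ:cocycle}) and (\ref{equ:recursion}), $\bF$ acts on $V$, preserving the first coordinate, and
\begin{equation}
\label{equ:twelve}
(\mathbf v,\mathbf y)f=(\mathbf vf,\ \mathbf yf_{\mathbf v}),\qquad
(ff')_{\mathbf v}=f_{\mathbf v}\,f'_{\mathbf vf}\qquad(\mathbf v\in V,\ \mathbf y\in\Omega).
\end{equation}
For $v\in\{0,1,2\}^{12}$ and $i\in\{1,2\}$, Proposition~\ref{prop:one_step} gives
\begin{align}
\label{equ:mixed}
\sum_{\mathbf x\in X^{12}}n_i(f_{(v,\mathbf x)})&\le\eta\,|f|+C &&\text{if }v\ne i^{12},\\
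\label{equ:constant}
\sum_{\mathbf x\in X^{12}}n_{i'}(f_{(v,\mathbf x)})&\le\eta^{12}|f|+C &&\text{if }v=i^{12}.
\end{align}
For (\ref{equ:mixed}), choose a letter of $v$ different from $i$.
Use (a) for $n_{i'}$ before that letter, (b) at that letter, and (a) for $n_i$ after it.
For (\ref{equ:constant}), use (c) twelve times, with $i$ and $i'$ interchanged.

\begin{proposition}
\label{prop:contraction}
For all $f\in\bF$, we have $\sum_{\mathbf v\in V}|f_{\mathbf v}|_{\bH}\le\frac14|f|+C$.
\end{proposition}

\begin{proof}
By (\ref{equ:length}) and (\ref{equ:mixed}), each $v$ other than $1^{12}$ and $2^{12}$
contributes at most $4\eta|f|+C$ to the sum.
By (\ref{equ:K}) and (\ref{equ:constant}), each of $1^{12}$ and $2^{12}$ contributes at most $K\eta^{12}|f|+C$.
Now apply (\ref{equ:choice}).
\end{proof}

\begin{corollary}
The growth function $\gamma$ of $\bH$ satisfies $\gamma(n)\le\exp(\kappa n^\beta)$
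for some $\kappa>0$ and $\beta<1$.
\end{corollary}

\begin{proof}
Put $M=|V|$. By (\ref{equ:twelve}), the image of $f$ in $\bH$ is determined by the action of $f$ on $V$
and the images in $\bH$ of the $M$ sections $f_{\mathbf v}$.
By Proposition~\ref{prop:contraction}, there is $N\ge1$ such that for all $n\ge N$,
\[
\gamma(n)\le M!\sum_{k_1+\dots+k_M\le n/2}\gamma(k_1)\cdots\gamma(k_M).
\]
Choose $\beta\in(0,1)$ with $\theta:=M^{1-\beta}2^{-\beta}<1$.
Then choose $\kappa$ so large that $\log\gamma(n)\le\kappa n^\beta$ for $n<N$, and
\[
\log M!+M\log(n+1)\le(1-\theta)\kappa n^\beta\qquad\text{for all }n\ge1 .
\]
The sum above has at most $(n+1)^M$ terms.
In each of them $k_1^\beta+\dots+k_M^\beta\le\theta n^\beta$, by concavity.
Induction on $n$ therefore gives $\log\gamma(n)\le(1-\theta)\kappa n^\beta+\theta\kappa n^\beta=\kappa n^\beta$.
\end{proof}

The same bound holds for the quotient $\bG$, which proves Theorem~\ref{thm:main}(iii).
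Groups of polynomial growth are Hopfian and $\bG$ is not, so $\bG$ has intermediate growth.

\section{Proof of Theorem~1.1({\rm iv})}
\label{sec:iv}

Suppose that some $f\in\bF$ has infinite order in $\bH$, and take such an $f$ with $|f|$ minimal.
We shall find $e\in\bF$ which has infinite order in $\bH$ and satisfies $|e|_{\bH}<|f|$.
This contradicts minimality.

Let $\mathbf v_1,\dots,\mathbf v_k$ be a cycle of $f$ on $V$, and put $e_l=(f^k)_{\mathbf v_l}$.
By (\ref{equ:twelve}), the $e_l$ are the cyclic permutations of the product
$f_{\mathbf v_1}\cdots f_{\mathbf v_k}$, so they are conjugate in $\bF$.
Moreover $(f^{kr})_{\mathbf v_l}=e_l^{\,r}$ for all $r\geq 1$.
If these elements had finite order in $\bH$ for every cycle, then so would $f$.
So we can choose the cycle so that they have infinite order in $\bH$.

Let $e$ be a cyclically reduced conjugate of $e_1$. Then $|e|\ge2$, and for all $i$ and $l$,
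\[
n_i(e_l^{\,r})=r\,n_i(e)+O(1)\qquad(r\to\infty).
\]
Let $v\in\{0,1,2\}^{12}$ be the common first coordinate of the $\mathbf v_l$.
We apply (\ref{equ:mixed}) or (\ref{equ:constant}) to $f^{kr}$, keep only the $k$ terms that belong to the cycle,
divide by $kr$, and let $r\to\infty$.

If $v$ is neither $1^{12}$ nor $2^{12}$, this gives $n_i(e)\le\eta|f|$ for $i=1,2$.
Since $e$ is cyclically reduced, at most half of its letters lie in $A_0$.
So $|e|_{\bH}\le|e|\le4\eta|f|<|f|$ by (\ref{equ:choice}).

If $v=i^{12}$ with $i\in\{1,2\}$, it gives $n_{i'}(e)\le\eta^{12}|f|$.
Here $n_{i'}(e)\ge1$, because $\bF_i$ has finite image in $\bH$.
So (\ref{equ:K}) and (\ref{equ:choice}) yield $|e|_{\bH}\le2K\eta^{12}|f|<|f|$.

Hence $\bH$ is a torsion group, and so is $\bG$. The proof of Theorem~\ref{thm:main} is complete.

\begin{thebibliography}{99}

\bibitem{Abels}
H.\ Abels, {\em An example of a finitely presented solvable group},
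in ``Homological group theory'', London Math. Soc. Lecture Note Ser. {\bf 36},
Cambridge Univ. Press, 1979, 205--211.

\bibitem{Bartholdi}
L.\ Bartholdi, {\em The growth of Grigorchuk's torsion group},
Internat. Math. Res. Notices (1998), no. 20, 1049--1054.

\bibitem{BE1}
L.\ Bartholdi and A.\ Erschler, {\em Growth of permutational extensions},
Invent. Math. {\bf 189} (2012), 431--455.

\bibitem{BE2}
L.\ Bartholdi and A.\ Erschler, {\em Imbeddings into groups of intermediate growth},
Groups Geom. Dyn. {\bf 8} (2014), 605--620.

\bibitem{BNZ}
L.\ Bartholdi, V.\ Nekrashevych and T.\ Zheng, {\em Growth of groups with linear Schreier graphs},
arXiv:2205.01792.

\bibitem{BS}
G.\ Baumslag and D.\ Solitar, {\em Some two-generator one-relator non-Hopfian groups},
Bull. Amer. Math. Soc. {\bf 68} (1962), 199--201.

\bibitem{Chou}
C.\ Chou, {\em Elementary amenable groups}, Illinois J. Math. {\bf 24} (1980), 396--407.

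\bibitem{Erschler}
A.\ Erschler, {\em Not residually finite groups of intermediate growth, commensurability and non-geometricity},
J. Algebra {\bf 272} (2004), 154--172.

\bibitem{Grigorchuk}
R.\ I.\ Grigorchuk, {\em Degrees of growth of finitely generated groups and the theory of invariant means},
Izv. Akad. Nauk SSSR Ser. Mat. {\bf 48} (1984), 939--985.

\bibitem{Grigorchuk2}
R.\ I.\ Grigorchuk, {\em Milnor's problem on the growth of groups and its consequences},
in ``Frontiers in complex dynamics'', Princeton Math. Ser. {\bf 51}, Princeton Univ. Press, 2014, 705--773.

\bibitem{Gromov}
M.\ Gromov, {\em Groups of polynomial growth and expanding maps},
Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 53} (1981), 53--73.

\bibitem{Hall}
P.\ Hall, {\em The Frattini subgroups of finitely generated groups},
Proc. London Math. Soc. (3) {\bf 11} (1961), 327--352.

\bibitem{Harpe}
P.\ de la Harpe, {\em Topics in geometric group theory}, Univ. of Chicago Press, 2000.

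\bibitem{KAL}
J.\ Kim, T.\ Arap kyzy and D.\ Lee,
{\em A recipe for constructing non-Hopfian relatively hyperbolic groups with Hopfian peripheral subgroups},
arXiv:2306.14215.

\bibitem{KL}
J.\ Kim and D.\ Lee, {\em A non-Hopfian relatively hyperbolic group with respect to a Hopfian subgroup},
arXiv:2304.10012.

\bibitem{Malcev}
A.\ I.\ Mal'cev, {\em On the faithful representation of infinite groups by matrices},
Mat. Sb. {\bf 8} (50) (1940), 405--422.

\bibitem{Mann}
A.\ Mann, {\em How groups grow}, London Math. Soc. Lecture Note Ser. {\bf 395}, Cambridge Univ. Press, 2012.

\bibitem{Nek1}
V.\ Nekrashevych, {\em A minimal Cantor set in the space of $3$-generated groups},
Geom. Dedicata {\bf 124} (2007), 153--190.

\bibitem{Nek2}
V.\ Nekrashevych, {\em Palindromic subshifts and simple periodic groups of intermediate growth},
Ann. of Math. (2) {\bf 187} (2018), 667--719.

\bibitem{SW}
M.\ Sapir and D.\ T.\ Wise,
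{\em Ascending HNN extensions of residually finite groups can be non-Hopfian and can have very few finite quotients},
J. Pure Appl. Algebra {\bf 166} (2002), 191--202.

\end{thebibliography}
\end{document}
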